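\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}\newcommand{\E}{\mathbb E}
\newcommand{\LL}{\mathcal L}\newcommand{\PP}{\mathcal P}
\newcommand{\JJ}{\mathcal J}\newcommand{\UU}{\mathcal U}
\newcommand{\DD}{\mathcal D}\newcommand{\eps}{\varepsilon}
\newcommand{\Br}{\operatorname{Br}}\newcommand{\Nm}{\operatorname{N}}

\title{Strong approximation in families with non-split fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L/\Q$ be cyclic and let $P$ be a polynomial of degree $n$ with $n$ distinct rational roots. We prove that the Brauer--Manin obstruction is the only obstruction to strong approximation on $\Nm_{L/\Q}(x)=P(t)$ off any set of $s(n)$ primes split in $L$, where $s(n)$ depends on $n$ alone. This covers $x^2+ay^2=P(t)$ in every degree. We also prove a fibration theorem that allows any number of non-split rational fibres, split by an abelian extension. Schinzel's hypothesis is not assumed.
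\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a variety over $\Q$ and $S$ a finite set of places. Strong approximation off $S$ is the assertion that, if $X$ has an adelic point, then $X(\Q)$ is dense in $X(\A^S)$. If the closure of $X(\Q)$ contains the projection of the Brauer--Manin set $X(\A)^{\Br}$, one speaks of strong approximation with Brauer--Manin obstruction off $S$. Either property determines which models of $X$ have $S$-integral points.

For homogeneous spaces with connected stabilizers the question is well understood \cite{CTX,BD}. Colliot-Th\'el\`ene and Harari \cite{CTH} went on to families of such spaces over the affine line, assuming that every fibre is split. They singled out
\begin{equation}\label{chatelet}
x^2+ay^2=P(t),\qquad \deg P\ge 3,
\end{equation}
as an equation that no available method could treat. Its singular fibres are not split, and its smooth fibres have infinite Brauer group modulo constants.

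For rational points, non-split fibres were first handled under Schinzel's hypothesis (see \cite{CTSS}). When they lie over rational points $e_1,\dots,e_n$, the work of Green, Tao and Ziegler made that hypothesis unnecessary \cite{BMS,HSW,HW}. One writes $t=x/y$ and lets both variables vary. For integral points the denominator is not free, and the forms $t-e_i$ pose a problem of twin prime type. The published results on \eqref{chatelet} accordingly assume Schinzel's hypothesis \cite{Gu,Mi,CWX}, or average over $P$ \cite{BST}, or replace $t$ by several variables \cite{DW}, or construct solutions for certain polynomials of low degree \cite{Ho,GA}.

We prove that for each $n\ge2$ there is an integer $s(n)$ for which the following three statements hold.

\medskip
\noindent\textbf{Theorem A} (Theorem \ref{norm}). {\it Let $L/\Q$ be cyclic, and let $P\in\Q[t]$ have degree $n$ and $n$ distinct rational roots. Let $S$ be a finite set of places containing $s(n)$ primes that split completely in $L$. Then the variety $\Nm_{L/\Q}(x)=P(t)$ satisfies strong approximation with Brauer--Manin obstruction off $S$.}
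\medskip

The primes in $S$ are arbitrary, and one set $S$ serves for all $P$ of degree $n$. It need not contain the real place or the primes of bad reduction.

\medskip
\noindent\textbf{Theorem B} (Theorem \ref{fibration}). {\it Let $X$ be a smooth integral $\Q$-variety and $f:X\to\mathbf A^1$ a morphism with geometrically integral generic fibre. Let $L/\Q$ be abelian and let $S$ be a finite set of at least $s(n)$ primes that split completely in $L$. Assume that

{\rm(i)} the non-split fibres lie over at most $n$ rational points and become split over $L$;

{\rm(ii)} for all but finitely many $t\in\Q$, the fibre $X_t$ has points at the places of $S$ and satisfies strong approximation off $S$.

\noindent Then $X$ satisfies strong approximation with Brauer--Manin obstruction off $S$.}
\medskip

Both follow from a substitute for Schinzel's hypothesis for linear polynomials.

\medskip
\noindent\textbf{Theorem C} (Theorem \ref{main}). {\it Let $e_1,\dots,e_n\in\Q$ be distinct and let $q_0\ge1$. Let $S$ be a set of at least $s(n)$ primes. Let $T\supset S$ be a finite set of places containing $\infty$, the primes up to $n$, and the primes in the denominators of the $e_i$. Given $t_v\in\Q_v$ for $v\in T\setminus S$, there is a $T$-integer $t$, arbitrarily close to these $t_v$, such that each $t-e_i$ is the product of a $T$-unit, one prime, and primes congruent to $1$ modulo $q_0$.}
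\medskip

These results do not settle \eqref{chatelet} completely. The roots of $P$ must be rational, and $s(n)$ is large. In particular we say nothing about the ring $\Z$ itself, where obstructions at infinity can also occur \cite{Be}.

Here is an outline of the proof. We take $t=x/u$ with $u$ an $S$-unit. Up to height $N$ there are only a power of $\log N$ such denominators, and they have no additive structure. A Cauchy--Schwarz inequality valid for an arbitrary set of common differences (Lemma \ref{words}) shows that they nevertheless suffice to transfer estimates from bounded functions to functions as sparse as the primes. The transference is in the spirit of \cite{GT1,CFZ}. Combined with Tao's entropy decrement argument \cite{Ta} and a second use of Cauchy--Schwarz, it lets us replace the denominator $u$ by $du$, with $d$ running up to any fixed power of $\log N$. This is done in \S3.

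It remains to prove Gowers uniformity in progressions of that length, which is the subject of \S2. Following \cite{MRT,MRTTZ}, a failure of uniformity produces local phases that are related by multiplication by primes. The use of a zero-free strip to make these relations expand is due to Walsh \cite{Wa}; see also \cite{Pi}. We reduce from nilsequences to finitely many polynomial phases, and exclude these by a majority vote modelled on \cite{BLR}. The zero-free strip is supplied by the recent theorem that \emph{no Dirichlet $L$-function vanishes in $\Re s>7/8$} \cite{OAI}. It is used only in Lemma \ref{expand}.

\medskip
\noindent\textbf{Conventions and notation.} A scheme over a field is split if it has a geometrically integral open subscheme. The letters $\ell,p$ denote primes, except that $p=1$ is allowed where stated. We write $\E$ for an average and $e(x)=e^{2\pi ix}$. Gowers norms $U^k$ on a progression are normalized so that $1$ has norm $1$. For nilmanifolds we follow \cite{GT2}, and we regard a horizontal character of $G/\Gamma$ as a homomorphism $G\to\R$ that is integral on $\Gamma$. We use the following facts.

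(F1) If $|f|\le\nu$ and $\|\nu-1\|_{U^{2n}}=o(1)$, then $\|f-f'\|_{U^n}=o(1)$ for some $f'$ with $|f'|\le1$ \cite{DK}. Such an $f$ has $\|f\|_{U^n}=o(1)$ if and only if its correlation with nilsequences of degree $<n$ and bounded complexity is $o(1)$ \cite{GTZ}.

(F2) A polynomial sequence in $G$ is the product of a smooth sequence, a sequence totally equidistributed in a subnilmanifold, and a rational periodic sequence. A polynomial sequence is totally equidistributed unless some non-trivial horizontal character takes it to a sequence that is smooth modulo $1$ \cite{GT2}.

\section{Uniformity in short progressions}

This section leads up to Theorem \ref{uniform}. We work in an ultrapower. We write $a\approx b$ if $a-b$ is infinitesimal, and ``almost all'' refers to Loeb measure. Call a set \emph{closed} if it is a countable intersection of internal sets. By countable saturation, the projection of a closed set is closed, and preimages can be chosen by an internal function. Also, a cover of a closed set by countably many internal sets has a finite subcover.

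Fix a standard $n\ge2$, unbounded $N$ and $A$, and put $\LL=\log N$. Let $q\le\LL$ be divisible by every standard positive integer, and let $r_0$ be prime to $q$. Let $u\le N^2$ be composed of primes dividing $q$, and let $K>0$ satisfy $q/K\approx0$. Let $\PP$ be the set of primes $p\equiv1\bmod q$ in $[\LL^{100},\LL^{200}]$, with probability proportional to $1/p$.

A \emph{modulus} is a standard multiple $\Delta$ of $qu$. A \emph{scale} is a number $x$ with $\LL^k\le x/u\le\LL^{2A}$ for all standard $k$. If $r$ is a class modulo $\Delta$ above $r_0\bmod q$, the \emph{window} $\omega=(x,r)$ is the set of integers of this class in $[x,2x]$. Put $\omega/p=(x/p,r/p)$.

Let $f,\nu$ be internal real functions on the class $r_0\bmod q$, with $|f|\le\nu$. We assume, for every modulus and every scale:
\begin{itemize}
\item[(a)] $\E_r\|\nu-1\|_{U^{2n}(\omega)}\approx0$.
\item[(b)] For $p\in\PP$ one has $f(pm)=Kf(m)$ and $\nu(pm)=K\nu(m)$ if $p\nmid m$, and $\nu(pm)\le K\nu(m)$ always. Moreover $\E_r\E_{m\in\omega}\nu(m)1_{p\mid m}\approx0$.
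\item[(c)] For standard $t>1$, the mean of $f$ on the class $r_0\bmod q$ in $[x,tx]$ is infinitesimal.
\end{itemize}
A window is \emph{regular} if $\|\nu-1\|_{U^{2n}(\omega)}\approx0$.

\begin{lem}\label{expand}
Let $\Delta'$ be a multiple of $q$ with $\log\Delta'\le\LL^2$, and let $H_{\Delta'}$ be the group of units modulo $\Delta'$ that are $1$ modulo $q$. Let $\JJ$ be the set of $p\in\PP$, $p\nmid\Delta'$, in an interval $[y,(1+\xi)y)\subset[\LL^{100},\LL^{200}]$ with $\xi\gg1/\LL$. In any internal unitary representation of $H_{\Delta'}$, the average of the elements of $\JJ$ is infinitesimally close in norm to the projection on the invariant vectors.
\end{lem}

\begin{proof}
By \cite{OAI} and the explicit formula, a character $\chi$ modulo $\Delta'$ satisfies
\[\sum_{p\le y}\chi(p)\log p=1_{\chi=\chi_0}\,y+O(y^{7/8}\log^2(\Delta'y)).\]
Detect $p\equiv1\bmod q$ by characters. A non-trivial character of $H_{\Delta'}$ then has mean $O(q\LL^5y^{-1/8})\approx0$ on $\JJ$.
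\end{proof}

The group $H_\Delta$ permutes the classes $r$ simply transitively. So if $E$ is an internal set of classes, then for almost all $r$ the proportion of $p\in\JJ$ with $rp\in E$ is infinitesimally close to the density of $E$, and likewise for $r/p$. This survives the deletion of an infinitesimal proportion of $\JJ$.

The next lemma is a form of the Tur\'an--Kubilius inequality.

\begin{lem}\label{TK}
Almost every window $\omega$ of a given scale has the following property. For every bounded internal function $\Phi$ on $\omega$ and almost all $p\in\PP$,
\[\E_{m\in\omega/p}f(m)\Phi(pm)\approx\E_{m\in\omega}f(m)\Phi(m).\]
\end{lem}

\begin{proof}
Put $e_p(m)=(p/K)1_{p\mid m}$. By (b) it suffices to show that $\E_p|\E_\omega f\Phi\,(e_p-1)|\approx0$. By Cauchy--Schwarz its square is
\[\ll\E_\omega\nu\cdot\E_{p,p'}|\E_\omega\nu\,(e_p-1)(e_{p'}-1)|,\]
which does not involve $\Phi$. Average the second factor over $r$. The terms $p\ne p'$ are infinitesimal by (a) and (b), applied at the scales $x$, $x/p$, $x/p'$, $x/pp'$. The terms $p=p'$ contribute $O(q/K)$ and an infinitesimal.
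\end{proof}

For an internal real polynomial $\psi$ of degree $<n$, let $\|\psi\|_\omega$ be the infimum of $\sup_{[x,2x]}|\psi-\mu|$ over the polynomials $\mu$ of degree $<n$ that are integer-valued on $r+\Delta\Z$.

\begin{lem}\label{rigid}
If $\|\psi\|_\omega$ is bounded, then $\|\psi(pT)\|_{\omega/p}\approx\|\psi\|_\omega$ for all $p\in\PP$. If it is unbounded, so is $\|\psi(pT)\|_{\omega/p}$, with at most one exception.
\end{lem}

\begin{proof}
A polynomial of degree $<n$ that takes bounded integer values at unboundedly many points is constant. This gives the first claim. Suppose that $\psi-\mu$ and $\psi-\mu'$ are bounded on $[x,2x]$, with $\mu$ integer-valued on the multiples of $p$ in $r+\Delta\Z$, and $\mu'$ on those of $p'\ne p$. Then $\mu-\mu'$ is an integer constant. For each $\ell$, one of these two progressions is $\ell$-adically dense in $r+\Delta\Z$. So $\mu$ is integer-valued on $r+\Delta\Z$.
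\end{proof}

Given an infinitesimal $\xi\ge1/\LL$, cut $\PP$ into \emph{slices} $\PP\cap[y,(1+\xi)y)$. For $p$ in the slice starting at $y$, put $\omega_p=(x/y,r/p)$. Suppose that polynomials $\psi_{\omega,1},\dots,\psi_{\omega,R}$ of degree $<n$ are internally attached to each window, with $R$ standard, and fix a standard $\eps_0>0$. Call the edge from $\omega$ to $\omega_p$ \emph{good} if the polynomials at each end are at mutual distance $\ge\eps_0$, and there is a permutation $i\mapsto i'$ with
\begin{equation}\label{edge}
\psi_{\omega,i}(pT)=\psi_{\omega_p,i'}(T)+\mu_i(T)+\eps_i(T).
\end{equation}
Here $\mu_i$ is integer-valued on the class of $\omega_p$, and $\eps_i$ is infinitesimal on its interval. Both $i'$ and $\mu_i$ are then unique.

\begin{prop}\label{abelian}
Let $\JJ_1,\JJ_2,\JJ_3$ be distinct slices, starting at $y_1,y_2,y_3$. Consider the windows at the eight scales $xy_1^{-b_1}y_2^{-b_2}y_3^{-b_3}$, $b\in\{0,1\}^3$, joined by the edges labelled by these slices. Assume that almost all these edges are good. Then for almost all $\omega$ at scale $x$, and each $i$, there is a standard $D\ge1$ with $\xi\|D\psi_{\omega,i}\|_\omega\approx0$.
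\end{prop}

\begin{proof}
By overspill we may bound the $\eps_i$ by one infinitesimal, which makes goodness internal. After deleting an infinitesimal proportion of each slice, every label is good at almost all windows. Write $p\cdot\omega$ for the other end of the edge labelled $p$ at $\omega$.

Let $Y$ be the set of pairs $(i,z)$, with $1\le i\le R$ and $z$ an internal rational polynomial of degree $<n$, taken modulo constants. To a good edge from $\omega$ to $\omega_p$ attach the bijection $\tau_p(i,z)=(i',z(pT)-\mu_i)$ of $Y$. To any other edge attach $(i,z)\mapsto(i,z(pT))$. In the opposite direction, $\tau_p$ denotes the inverse. By the uniqueness in \eqref{edge}, these maps commute around every square of good edges.

\emph{Step 1: lifting long products.} Consider the four scales with $b_3=0$. Let $\gamma=d/d'$, where $d$ and $d'$ are products of equally many primes of $\JJ_3$. It acts on windows by $r\mapsto r/\gamma$. A \emph{lift} of $\gamma$ is an internal family of bijections
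\[\pi_\omega(i,z)=(\sigma_\omega(i),\,z(\gamma T)+\lambda_{\omega,i}),\qquad n!\,(\Delta d')^n\lambda_{\omega,i}\in\Z[T],\]
from the copy of $Y$ at $\omega$ to the copy at $\gamma\omega$. Its \emph{defect} is the maximum, over the four scales and $p\in\JJ_1\cup\JJ_2$, of the proportion of $\omega$ with $\pi_{p\cdot\omega}\tau_p\ne\tau_p\pi_\omega$. We claim that every $\gamma$ has a lift of defect at most $\eps_1=10^{-3}$.

The identity lifts $1$. Going down by $p\in\JJ_3$ and up by $p'\in\JJ_3$ turns a lift of $\gamma$ into a lift of $\gamma p/p'$, and increases the defect by an infinitesimal. By internal induction it is therefore enough to improve a lift of defect $\le\eps_1$ to one of infinitesimal defect.

Let $v_p(\omega)=\tau_p^{-1}\pi_{p\cdot\omega}\tau_p$ be the vote of $p$ at $\omega$. Take one of $p,p'$ in $\JJ_1$ and the other in $\JJ_2$. Call $(\omega,p,p')$ \emph{sound} if the squares labelled $p,p'$ commute at $\omega$ and at $\gamma\omega$, and $\pi$ commutes with $\tau_p$ at $p'\cdot\omega$. In that case $v_{p'}$ commutes with $\tau_p$ at $\omega$. If $(\omega,p',p)$ is sound too, then $v_p(\omega)=v_{p'}(\omega)$, since both are transported from the opposite corner of the square.

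By Lemma \ref{expand}, for each $p$ and almost all $\omega$, the triple is sound for all but a proportion $2\eps_1$ of the $p'$. So for almost all $\omega$ one value receives at least $9/10$ of the votes of each slice. Let $\pi'_\omega$ be this value, and keep $\pi_\omega$ if there is none. For each $p$ and almost all $\omega$, some $p'$ is sound and votes with the majority at both $\omega$ and $p\cdot\omega$. Thus $\pi'$ has infinitesimal defect. Finally, the vote of $p$ can add only a power of $p$ to the denominators, and the majority contains two different primes. So $\pi'$ is a lift, and the claim follows.

\emph{Step 2: separating a rational part.} By the pigeonhole principle, two distinct sets of $\lfloor\LL\rfloor$ primes of $\JJ_3$ have products $d\equiv d'\bmod\Delta$. Then $\gamma=d/d'\ne1$ fixes every window. Take a lift of infinitesimal defect. The map $\pi_\omega^{R!}$ fixes each $i$ and is affine in $z$, with eigenvalues $\gamma^{jR!}\neq1$ for $1\le j<n$. So it has one fixed point $z_{\omega,i}$ for each $i$. These points correspond to each other along almost all edges labelled by $\JJ_1$, and have a common denominator $B$ with $\log B\ll\LL\log\LL$.

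Give $z_{\omega,i}$ the real constant term $\psi_{\omega,i}(0)$, and put $\rho_{\omega,i}=\psi_{\omega,i}-z_{\omega,i}$. By \eqref{edge}, for almost all $\omega$ at scale $x$ and $p\in\JJ_1$,
\begin{equation}\label{two}
z_{\omega,i}(pT)=z_{\omega_p,i'}+\mu_i+\eps_i(0),\qquad
\rho_{\omega,i}(pT)=\rho_{\omega_p,i'}+\eps_i-\eps_i(0).
\end{equation}

\emph{Step 3: the real part is small.} Fix $j\geq1$. For a window $\omega$ of scale $x'$, let $b(\omega)$ be the largest absolute value of the coefficient of $T^j$ in the $\rho_{\omega,i}(x'T)$. Then $b(\omega_p)\approx(p/y_1)^jb(\omega)$ on almost all edges. Let $\beta$ be a quantile of $b$ at scale $x$, of standard order in $(0,1)$, and let $\beta'$ be a median at scale $x/y_1$. Lemma \ref{expand}, applied to the first and the last third of $\JJ_1$, gives up to infinitesimals
\[(1+2\xi/3)^j\beta\le\beta'\le(1+\xi/3)^j\beta.\]
So $\xi\beta\approx0$. Hence $\xi\rho_{\omega,i}$ is infinitesimal on $[x,2x]$ for almost all $\omega$.

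\emph{Step 4: the rational part has bounded order.} For $m\equiv r_0\bmod q$, taken modulo $\Delta B$, put $\Psi_j(m)=\sum_ie(jz_{\omega,i}(m))$ with $\omega=(x,m\bmod\Delta)$. By \eqref{two}, $\Psi_j(pm)$ is almost everywhere infinitesimally close to a function of $m$ alone. By Lemma \ref{expand}, $\Psi_j$ is infinitesimally close in $L^2$ to an $H_{\Delta B}$-invariant function. Take $j\le R$ and use Newton's identities. For almost all $r$ and almost all orbits, $e(z_{\omega,i}(m))$ is then concentrated near at most $R$ points as $m$ runs through the part of the orbit in the class $r$.

Let $D\geq1$ be least such that $Dz_{\omega,i}$ is constant modulo $1$ on $r+\Delta\Z$. If $D$ is unbounded, it has an unbounded prime power factor $\ell^k$. On the sets just considered, the components of $m$ at different primes are independent. If $\ell\mid\Delta$, the component at $\ell$ is uniform in $r+\Delta\Z_\ell$. If not, $\ell$ is unbounded, and for almost all orbits the component is uniform in $\Z_\ell^\times$, a set of measure $\approx1$. In both cases Weyl's estimate shows that $e(z_{\omega,i}(m))$ is equidistributed, a contradiction. So $D$ is standard, and $\|D\psi_{\omega,i}\|_\omega\le1+D\sup_{[x,2x]}|\rho_{\omega,i}|$.
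\end{proof}

Let $G/\Gamma$ be a standard filtered nilmanifold of degree $<n$. A \emph{wave} on a regular window $\omega$ is an internal polynomial sequence $g$ in $G$ such that $\|\eta\circ g\|_\omega$ is unbounded for every standard non-trivial horizontal character $\eta$. By (F2), $(m/x,g(m)\Gamma)$ is then equidistributed in $[1,2]\times G/\Gamma$. For continuous $\phi$ write $\phi[g](m)=\phi(m/x,g(m)\Gamma)$. By (F1) there is a function $a$ with $|a|\le1$ and
\[\E_\omega f\,\phi[g]\approx\int a\phi\quad\text{for all }\phi.\]
We call $a$ the \emph{profile} of $g$. The first half of the next proof is a version of the large sieve for nilsequences of \cite{MRTTZ}.

\begin{prop}\label{finite}
Assume that the centre of $G$ has dimension one, and that $a$ has a non-zero component along a non-trivial central character $\zeta$. Let $\eta=\zeta$ if $G$ is abelian, and let $\eta$ be any non-trivial horizontal character otherwise. There is a standard bound, valid on all regular windows, for the number of polynomials $\eta\circ g$ with $g$ a wave of profile $a$, counted up to infinitesimal distance.
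\end{prop}

\begin{proof}
Call two waves equivalent if $g'(m)\Gamma=\eps(m/x)g(m)\Gamma$ on $\omega$, where $\eps$ is a polynomial map of bounded degree and coefficients. Choose $\phi$, transforming by a non-trivial central character, with $\int a\phi\ne0$. By (F1) and Bessel's inequality there is a finite maximal family of waves of profile $a$ whose functions $\phi[g]$ have infinitesimal inner products. For any wave $g'$ of profile $a$, the function $\phi[g']$ correlates with $\phi[g]$ for some $g$ in the family.

By (F2) write $(g,g')=(\eps h\gamma,\eps'h'\gamma')$, with $(h,h')$ totally equidistributed in a rational subgroup $J$ of $G\times G$. Since $g$ and $g'$ are waves, both projections of $J$ are onto. So $J\cap(1\times G)$ is a connected normal subgroup of $1\times G$. If it were non-trivial it would contain the centre, and the correlation would be infinitesimal. Thus $J$ is the graph of a rational automorphism $\sigma$, and
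\[g'=\eps'\sigma(\eps)^{-1}\cdot\sigma(g)\cdot\sigma(\gamma)^{-1}\gamma'.\]
There are countably many possibilities for $\sigma$ and for the rational periodic sequence $\sigma(\gamma)^{-1}\gamma'\Gamma$. So the waves of profile $a$ fall into countably many classes. They form a closed set and each class is a countable union of internal sets, so there are finitely many classes. Regularity and inequivalence are closed conditions. If the number of classes had no standard bound, saturation would therefore give a regular window with infinitely many.

Now let $g,g'$ be equivalent, both of profile $a$, and replace $\eps$ by its standard part. For $y$ in a set of positive measure, $\eps(y)$ fixes a non-zero vector of $L^2(G/\Gamma)$ with central character $\zeta$. We recall Mautner's argument that such an element $\exp Z$ is central. Otherwise choose $Z'$ with $[Z,Z']\ne0$, and $k$ maximal with $Z''=(\operatorname{ad}Z)^kZ'\ne0$. As $j\to\infty$,
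\[\exp(jZ)\exp(tj^{-k}Z')\exp(-jZ)\longrightarrow\exp(tZ''/k!),\]
so $\exp(\R Z'')$ fixes the vector. Repeating this, we descend the lower central series until the centre fixes the vector, which is absurd. Hence $\eps(y)$ lies in the discrete group $\ker\zeta$, and $\eps$ is a constant of that group. If $G$ is not abelian, its centre lies in $[G,G]$. In both cases $\eta(\eps)\in\Z$, so $\|\eta\circ g-\eta\circ g'\|_\omega\approx0$.
\end{proof}

\begin{theo}\label{uniform}
Under {\rm(a), (b), (c)}, one has $\|f\|_{U^n(\omega)}\approx0$ for almost all windows of any given modulus and scale.
\end{theo}

\begin{proof}
Suppose not. Apply (F1) and (F2), and split the windows according to the period of the rational factor. For some modulus, scale and $G/\Gamma$, a set of windows of positive measure carries waves of non-zero profile. Take $\dim G$ minimal. On a set of positive measure the profile has a non-zero component along a fixed character $\zeta$ of the centre. We could divide $G$ by the identity component of $\ker\zeta$. So either $G$ is trivial, or its centre has dimension one and $\zeta$ is non-trivial.

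Suppose that waves $g_\omega$ are chosen internally on a closed set of windows of scale $x$. By Lemmas \ref{TK} and \ref{rigid}, for almost all $(\omega,p)$ the sequence $g_\omega(pT)$ is a wave with the same profile on $\omega/p$, and so on $\omega_p$. If the set has positive measure, Lemma \ref{expand} shows that, for almost every slice, \emph{almost every} window at scale $x/y$ receives such a wave. We call this descent. It holds for any choice of $\xi$.

Choose weakly compact sets of profiles shrinking to a point $a$ with non-zero $\zeta$-component, each of which occurs on a set of windows of positive measure. By descent and saturation, $a$ itself occurs on almost every window of some scale. If $G$ is trivial, this contradicts (c).

Otherwise Proposition \ref{finite} applies. Let $R$ be the largest integer such that, for some scale and some standard $\eps_0>0$, a set of windows of positive measure carries $R$ waves of profile $a$ whose polynomials $\eta\circ g$ are at mutual distance $\ge2\eps_0$, up to an infinitesimal. By descent and Lemma \ref{rigid}, this property holds for almost all windows of some scale $x$. Choose such polynomials $\psi_{\omega,1},\dots,\psi_{\omega,R}$ internally, on all windows that have the property. By overspill there is an infinitesimal $\xi\ge1/\LL$ with $\|D\psi_{\omega,i}\|_\omega\ge1/\xi$ for all standard $D\geq 1$, all $i$ and almost all $\omega$ at scale $x$.

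Use this $\xi$ to define the slices. If the property holds almost everywhere at one scale, then for almost every slice it does so at the lower scale, and the maximality of $R$ makes almost all edges between the two good. By Fubini's theorem, almost every triple of slices satisfies the hypothesis of Proposition \ref{abelian}. Its conclusion contradicts the choice of $\xi$.
\end{proof}

\section{Enlarging the denominator}

We return to standard language and fix the following data, on which implied constants may depend.
\begin{itemize}
\item Distinct integers $h_1,\dots,h_n$, and primes $S=\{\ell_1,\dots,\ell_s\}$, with $s$ large in terms of $n$.
\item An interval $I=[t^-,t^+]$ containing no $-h_i$, with $t^\pm\in\Z[1/\ell_1]$.
\item An integer $W=W_SW'$, with $W_S$ its $S$-part. It is divisible by the primes of $S$, the primes up to $n$, and the primes dividing a difference of two of the numbers $-h_i,t^\pm$.
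\item An integer $x_0\equiv1\bmod W_S$ such that, with $g_i=\gcd(x_0+h_i,W')$, each $W/g_i$ has the same prime factors as $W$.
\end{itemize}
Four large parameters $w,M,A,K$ will be chosen in this order. The parameter $N$ tends to infinity after them, $o(1)$ refers to this limit, and $\LL=\log N$.

Put $v_j=\ell_j^{\varphi(W')}$, take $N$ to be a power of $v_1\cdots v_s$, and let
\[\UU=\{Nv_1^{a_1}\cdots v_s^{a_s}:0\le a_j<\LL^{1/2}\}.\]
For $u\in\UU$, the class $r_i$ of $x_0+uh_i$ modulo $W$ does not depend on $u$. We restrict $N$ so that $\LL^{1/4}$ is comparable to the denominator of a convergent of $\log v_1/\log v_2$. This convergent and the preceding one give a basis $\eta_1,\eta_2$ of the group $\langle v_1,v_2\rangle$, with exponents $O(\LL^{1/4})$ and $\log\eta_j=O(\LL^{-1/4})$.

Put $\delta=2^{-n}/100$ and $b=(1-\delta)^M/200$. Let $\PP_0$ and $\PP_1$ be the sets of primes in $[\LL^{b\delta/2},\LL^A]$ congruent to $1+W$ and to $1$ modulo $2W$, respectively. Let $\kappa_\ell$ be $1$ on $\PP_0$, $K$ on $\PP_1$, and $0$ for the other primes $\ell\nmid W$. Put
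\[\nu_\ell(m)=\frac{1+(\kappa_\ell-1)1_{\ell\mid m}}{1+(\kappa_\ell-1)/\ell}.\]
Let $k_0$ be large in terms of $n$, and put $\gamma=1/(10k_0)$ and $y=\exp(\LL^{1/2})$. Let $(\lambda_e)$ be an upper bound sieve of level $N^\gamma$ for the primes in $(y,N^{\gamma/10}]$, with $\lambda_1=1$, $|\lambda_e|\le1$ and $\sum\lambda_e/e\asymp\prod(1-1/\ell)$, the product being over these primes. Define
\[\nu(m)=\frac{\sum_{e\mid m}\lambda_e}{\sum_e\lambda_e/e}\prod_{\ell\le y,\ \ell\nmid W}\nu_\ell(m).\]
Let $F_i(m)=\nu(m)$ if $m\equiv r_i\bmod W$ and $|m|/g_i$ is a prime larger than $N^{1/2}$ times a product of primes of $\PP_0\cup\PP_1$. Let $F_i(m)=0$ otherwise. For $p\in\PP_0\cup\PP_1$, replacing $m$ by $pm$ multiplies $\nu$ and $F_i$ by $\kappa_p$ if $p\nmid m$, and leaves them unchanged if $p\mid m$. Put
\[\theta=\Big(\LL\sum_e\frac{\lambda_e}e\prod_{\ell\le y}\big(1-\frac1\ell\big)\Big)^{-1}\asymp\gamma.\]

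\begin{lem}\label{sieve}
Let $k\le k_0$, and let $\nu^{(1)},\dots,\nu^{(k)}$ be subproducts of the product defining $\nu$. Let $x$ run through a progression with difference $q\le\LL^{O(1)}$ and at least $N^{1/2}$ terms, on which $1\le|x+a_j|\le N^2$. Put $\Theta=\prod_{j<j'}(a_j-a_{j'})$. If $\Theta\ne0$, then for every $C$
\[\E_x\prod_j\nu^{(j)}(x+a_j)=\prod_{\ell\le y}\beta_\ell+o(\LL^{-C}),\]
where $\beta_\ell$ is the mean of the factors at $\ell$ over a period. In all cases the left side is at most $\LL^{O_k(1)}$ for large $N$.

Moreover, $F_i-\theta\nu$ has mean $o(1)$ on any fixed progression inside $r_i\bmod W$, between $x$ and $tx$, for $|x|=N^{1+o(1)}$ and fixed $t>1$.
\end{lem}

\begin{proof}
Expand the sums over $e$ and the factors at $\PP_1$. Products of primes of $\PP_1$ that exceed $N^\gamma$ contribute a negative power of $N$, by Rankin's trick and the divisor bound. Each remaining term is a subprogression of index at most $N^{1/5}$, sifted by primes up to $y$. The fundamental lemma of the sieve evaluates it with relative error $\exp(-c\LL^{1/2})$, for some $c>0$. The sum over $e_1,\dots,e_k$ is $\LL^{O_k(1)}$. If $\Theta\ne0$, this sum factors up to an error $\LL^{O_k(1)}/y$, because $\Theta$ has $O(\LL)$ prime factors.

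For the last claim, sum the prime number theorem in progressions over the cofactor composed of $\PP_0\cup\PP_1$. Cofactors above $y$ are negligible, and
\[\frac{1+\kappa_\ell/(\ell-1)}{1+(\kappa_\ell-1)/\ell}=\Big(1-\frac1\ell\Big)^{-1}.\qedhere\]
\end{proof}

For $\ell\nmid q$ we have
\begin{equation}\label{beta}
\beta_\ell=1+O(\ell^{-2}+1_{\ell\mid\Theta}\,\ell^{-1}),
\end{equation}
where the constant depends on $K$ only if $\ell\in\PP_1$.

\begin{lem}\label{words}
Let $s_0(Y),\dots,s_m(Y)$ be integer-valued functions of a finite random variable $Y$. Let $f_0,\dots,f_m$ and $\mu_1,\dots,\mu_m$ be finitely supported real functions on $\Z$, with $|f_a|\le\mu_a$ for $a\ge1$. Put $r=2^m-1$. Then
\[\Big|\sum_x\E\prod_{a=0}^mf_a(x+s_a(Y))\Big|\le A_1^{1/2}A_2^{1/4}\cdots A_r^{1/2^r}B^{1/2^r},\]
where $A_1,\dots,A_r,B$ are non-negative and have the form
\[\sum_x\E\prod_{\mathbf a\in\Omega}\phi_{\mathbf a}\big(x+s_{a_1}(Y_1)+\dots+s_{a_k}(Y_k)\big).\]
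Here the $Y_j$ are independent copies of $Y$, and $\Omega\subset\{0,\dots,m\}^k$ is a non-empty set of $O_m(1)$ distinct words. In the $A_j$ each $\phi_{\mathbf a}$ is one of the $\mu_a$. In $B$ each is $f_0$ or one of the $\mu_a$, and $f_0$ occurs.
\end{lem}

\begin{proof}
Take an expression of this form, a position $j$ and a letter $a$. Replace $x$ by $x-s_a(Y_j)$. The factors with $a_j=a$ no longer depend on $Y_j$. Bound them by their majorants and apply Cauchy--Schwarz with the product of these majorants as weight, which doubles $Y_j$ into $Y_j,Y_j'$. Then replace $x$ by $x+s_a(Y_j)+s_a(Y_j')$. A word with $a_j=a$ now has $(a,a)$ in that place. A word with $a_j=c\ne a$ is replaced by two words, with $(c,a)$ and $(a,c)$ in that place. The words remain distinct.

Do this in rounds $a=1,\dots,m$. In round $a$, treat in turn the $2^{a-1}$ positions present at its start. At that moment the letter $a$ occurs only in the words carrying $f_a$, once in each, and it occurs in every position. During the round, other words acquire this letter only in positions already treated. So the round replaces all copies of $f_a$, and nothing else, by majorants.
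\end{proof}

A \emph{block} is a pair $(p,\DD)$, where $p\in\{1\}\cup\PP_0\cup\PP_1$ and $\DD$ is a set of multiples of $p$ in an interval $[Q,2Q]$, all congruent to $1$ modulo $W$. With $\kappa_1=1$, define a multilinear form in $G=(G_1,\dots,G_n)$ by
\[C(p,\DD)=\kappa_p^{-n}\,\E_{u\in\UU}\,\E_{d\in\DD}\,\frac{Wp}{du|I|}
\sum_{\substack{x\in duI,\ p\mid x\\x\equiv x_0\bmod W}}\ \prod_iG_i(x+duh_i).\]
Our goal is to show that $C(1,\{1\})>0$ for $G=F$. Dividing $x$ by $p$, and discarding by Lemma \ref{sieve} the terms in which $p^2$ divides an argument, we get
\begin{equation}\label{dilate}
C(p,p\DD)=C(1,\DD)+o(1)\qquad\text{for }G=F.
\end{equation}

Let $\DD(Q)$ be the set of $d\in[Q,2Q]$ with $d\equiv1+W\bmod 2W$ and no prime factor up to $w$. Define a random sequence by $Q_0=\LL^A$ and $Q_{k+1}=Q_k/p$, where $p$ is drawn from $\PP_1\cap[Q_k^{\delta/2},Q_k^\delta]$ with probability proportional to $1/p$. Let $\mathbf Q$ be chosen uniformly among the first $M$ terms that are at most $\LL^{1/200}$. Then $\mathbf Q\ge\LL^b$, and $\mathbf Q$ lies in a given interval $[Q,2Q]$ with probability $O(1/(M\log Q))$. We study two forms:
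\begin{align*}
\Lambda_0&=\E_{\mathbf Q}\Big(\E_{p\in\PP_0\cap[\mathbf Q,2\mathbf Q]}C(p,\{p\})-C(1,\DD(\mathbf Q))\Big),\\
\Lambda_1&=\E_p\,C(p,p\DD(Q/p))-C(1,\DD(Q)).
\end{align*}
In $\Lambda_1$, the number $Q\in[\LL^b,\LL^A]$ is arbitrary and $p$ is drawn as in a step from $Q$. A given prime $p$ has probability $O(1/(Mp))$ in $\Lambda_0$ and $O(1/p)$ in $\Lambda_1$. Write
\[\|\Lambda\|_\mu=\limsup_{N\to\infty}\ \sup_{|G_i|\le\mu}|\Lambda(G)|,\]
with a supremum over $Q$ as well for $\Lambda_1$.

\begin{prop}\label{transfer}
Let $z\ge w$. For $\Lambda=\Lambda_0$ put $\nu'=\prod_{\ell\le z}\nu_\ell$. For $\Lambda=\Lambda_1$ put $\nu'=\prod_{\ell\le z}\nu_\ell\prod_{\ell\in\PP_1}\nu_\ell$. Then
\[\|\Lambda\|_\nu\ll(\|\Lambda\|_{\nu'}+1/z)^c,\]
where $c>0$ and the implied constant do not depend on $z,w,M,A,K$.
\end{prop}

\begin{proof}
We pass from $\nu'$ to $\nu$ for one index $i$ at a time, each other $G_a$ being bounded by $\nu$ or by $\nu'$. Give an integer $m\equiv r_i\bmod W$ with $2^j\le|m|<2^{j+1}$ the mass $W2^{-j}\LL^{-1/2}$. We keep only the $O(\LL^{1/2})$ values of $j$ that occur, so that $\int\nu\ll1$. Then $\Lambda(G)=\int G_iD$, where $D$ is a difference of two averages over blocks of
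\[\kappa_p^{-n}\,p1_{p\mid m}\ \E_{u,d}\,\frac{2^j\LL^{1/2}}{du|I|}\,1_{m\in du(I+h_i)}\prod_{a\ne i}G_a(m+du(h_a-h_i)).\]
We shall prove that, for large $N$,
\begin{equation}\label{moments}
\int\nu'|D|^3\ll1,\qquad\Big|\int(\nu-\nu')D^2\Big|\ll z^{-c}+o(1).
\end{equation}
This suffices, since it gives $(\int\nu|D|)^2\ll(\int\nu'|D|)^{1/2}+z^{-c}+o(1)$.

\emph{Cells.} Expand $D^k$ for $k=2,3$. Fix $j$ and the $k$ blocks, and let $\Pi$ be the least common multiple of $p_1,\dots,p_k$. The factors $p1_{p\mid m}$ restrict $m$ to the multiples of $\Pi$ and give the tuple of blocks the weight $p_1\cdots p_k/\Pi$. Since each prime has probability $O(1/p)$, the resulting measure on tuples of primes is dominated by a bounded sum of laws in which the distinct primes are drawn independently.

In each block only the $u$ with $Qu\asymp2^j$ contribute. They form a proportion $O(\LL^{-1/2})$ of $\UU$. So the weights in $D$ define a measure of mass $O(1)$ on these pairs $(d,u)$, uniform up to bounded factors. Split it into \emph{cells} according to $du\bmod\Pi$. On a tuple of cells, the factors $\nu_p$ with $p\mid\Pi$ are constant, and they are cancelled by the $\kappa_p^{-n}$. The only exception is when some $d$ is divisible by the prime of another block, different from its own and lying in $\PP_1$. This has mass at most a negative power of $\LL$. It costs a constant depending on $K$, times a power of $\log\LL$, and so is negligible.

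For $\ell\nmid W\Pi$, take in each cell the largest mass of a set $\{du\equiv\text{const}\bmod\ell\}$. Let $\alpha_\ell$ be the sum over the cells, averaged over the blocks. Define $\alpha_0$ likewise with the sets $\{du=\text{const}\}$. The product $du$ determines $d$ and $u$. We have $\Pi\le\LL^{1/2}$ for $\Lambda_0$ and $\Pi\le|\DD|$ for $\Lambda_1$. Therefore
\begin{equation}\label{alpha0}
\alpha_0\ll\LL/|\UU|\ll\LL^{1-s/2}.
\end{equation}
We claim that for each fixed $C$ and all $z'\geq1$,
\begin{equation}\label{alpha}
\sum_{z'<\ell\le\LL^2}\alpha_\ell\,\frac{(\log\ell)^C}\ell\ll z'^{-1/10}+o(1).
\end{equation}
For $\Lambda_1$, fix $u$. Within a cell, $d$ runs through progressions of length at least $Q^{1/2}$, so $\alpha_\ell\ll1/\ell+Q^{-1/3}$.

For $\Lambda_0$, fix $d$. The event $\ell\mid d$ has mass $O(1/\ell+\LL^{-b/3})$. Multiply $u$ by $\eta_1^{\varphi(\Pi)k_1}\eta_2^{\varphi(\Pi)k_2}$ with $0\le k_1,k_2\le\LL^{1/50}$. This preserves $u\bmod\Pi$, and changes $\log u$ by $o(1)$ and its exponents by $o(\LL^{1/2})$. So it carries the cells into disjoint sets of total mass $O(1)$. If $o_\ell$ is the order of $v_1$ modulo $\ell$, one of $\eta_1,\eta_2$ has order at least $o_\ell^{1/2}$. Averaging over $k_1,k_2$ gives
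\[\alpha_\ell\ll\ell^{-1}+\LL^{-b/3}+o_\ell^{-1/2}\,\E\gcd(\varphi(\Pi),\ell-1).\]
The last mean is $\ell^{o(1)}$ as $\ell\to\infty$, by the Brun--Titchmarsh inequality. Only $O(Y^2)$ primes have $o_\ell\le Y$, so only $O(Y^{1/2})$ primes $\ell\le Y$ have $o_\ell\le\ell^{1/4}$. For these we use $\alpha_\ell\ll1$, and \eqref{alpha} follows.

\emph{Proof of \eqref{moments}.} On a pair of cells, $m$ lies in one class modulo $W\Pi$, and all shifts are constant modulo $W\Pi$. Apply Lemma \ref{words} on this progression, with $Y=(d_1u_1,d_2u_2)$ and $f_0=\nu-\nu'$. The other functions are the $2n-2$ factors $G_a$ and four indicators of half-lines, which express the conditions $m\in du(I+h_i)$. Cut each function and its majorant off to the interval of length $O(2^j)$ on which it is used. By H\"older's inequality, it suffices to bound the averages over the cells of the normalized $A_1,\dots,A_r,B$.

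Let $\Theta$ be the product of the differences of the arguments in one of these expressions. Two distinct words differ at some position. There the difference of their shifts is a linear form in the two independent components of $Y$, and it is non-zero modulo every $\ell\nmid W$. So the events $\Theta=0$ and $\ell\mid\Theta$ have mass $O(\alpha_0)$ and $O(\alpha_\ell)$. By \eqref{alpha0} and Lemma \ref{sieve}, the first event contributes $o(1)$ once $s$ is large in terms of $n$. \emph{This determines $s(n)$.}

When $\Theta\ne0$ we use Lemma \ref{sieve} and \eqref{beta}. Ranges of $x$ with fewer than $N^{1/2}$ terms are negligible, as are the prime factors of $\Theta$ above $\LL^2$. We have
\[\prod_{\ell\mid\Theta}(1+C/\ell)-\prod_{\ell\mid\Theta,\ \ell\le z'}(1+C/\ell)\ll\sum_{\ell\mid\Theta,\ \ell>z'}\frac{(\log\ell)^C}\ell.\]
So \eqref{alpha} shows that the $A_j$ have bounded mean, and that the factors at the primes of $\PP_1$ not dividing $\Pi$ change all means by $o(1)$. Expand the copies of $\nu-\nu'$ in $B$. The signs add up to zero, and all terms have the same range of $x$ and the same local factors up to $z$. Hence $B$ has mean $O(z^{-1/10})+o(1)$. This proves the second estimate. The first follows from the same bounds for the local factors, applied directly to the $3n-2$ arguments in $|D|^3$.
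\end{proof}

The next proof adapts the argument of \cite{Ta}, as used in \cite{TT}.

\begin{lem}\label{entropy}
With $z=w$ one has $\|\Lambda_0\|_{\nu'}\le\eps(w)+O_w(M^{-1/2})$, where $\eps(w)\to0$ as $w\to\infty$.
\end{lem}

\begin{proof}
We first show that for $|G_i|\le1$,
\begin{equation}\label{decouple}
\sum_{p\in\PP_0,\ \LL^b\le p\le2\LL^{1/200}}\frac1p\,|C(p,\{p\})-C(1,\{p\})|\ll M^{1/2}.
\end{equation}
Absorb the condition modulo $W$ into $G_1$. By convexity we may then assume that the $G_i$ take the values $\pm1$. Put $v=v_1$. For $v^k\le p<v^{k+1}$, replace $u$ by $u_k=uv^{-k}$, which changes the averages by $o(1)$. Now fix $u$.

Let $r$ be uniform in $[0,u_k)$. Let $\mathbf X_k$ list the values $G_i(r+ju_k)$ for $-Cv^k\le j<Cv^k$, with $C$ a large integer. Let $\mathbf Y_l$ list the residues of $r$ modulo the primes of $\PP_0$ in $[v^l,v^{l+1})$. The list $\mathbf X_{k+1}$ at $r'$ is made up of the lists $\mathbf X_k$ at $r'+au_{k+1}$, $0\le a<v$. Given $a$, the residues of these two integers determine each other. Hence the entropies satisfy
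\[H(\mathbf X_{k+1}\mid\mathbf Y_{\le k})\le vH(\mathbf X_k\mid\mathbf Y_{\le k})=v\big(H(\mathbf X_k\mid\mathbf Y_{<k})-I_k\big),\]
where $I_k$ is the mutual information of $\mathbf X_k$ and $\mathbf Y_k$ given $\mathbf Y_{<k}$. So $\sum I_kv^{-k}\ll1$.

For this $u$, the term at $p$ in \eqref{decouple} is $O(p^{-1}\E Z_p+p^{-2})$, where, for a suitable sign,
\[Z_p=\pm\frac1p\sum_{j\in pI}(p1_{p\mid r+ju_k}-1)\prod_iG_i(r+(j+ph_i)u_k).\]
This is a bounded function of $\mathbf X_k$ and $r\bmod p$. If $\mathbf Y_k$ were uniform and independent of $(\mathbf X_k,\mathbf Y_{<k})$, these $O(v^k/k)$ variables would be conditionally independent with mean zero. The true law has relative entropy $I_k+o(1)$ with respect to that one, because the product of all the primes involved is $N^{o(1)}$. Hoeffding's lemma and the entropy inequality give $\sum_p\E Z_p\ll((I_k+1)v^k/k)^{1/2}$. Divide by $v^k$ and apply Cauchy--Schwarz in $k$. As $\sum1/k\ll M$, this proves \eqref{decouple}.

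So, at a cost of $O_w(M^{-1/2})$, we may replace $C(p,\{p\})$ by $C(1,\{p\})$ in $\Lambda_0$. Put $q=2W\prod_{\ell\le w}\ell$, and fix $u$, $x\bmod qu$ and $d\bmod q$. By the theorem of Green, Tao and Ziegler \cite{GT1,GT3,GTZ}, the normalized von Mangoldt function on a reduced class modulo $q$ differs from $1$ in $U^n$ norm by a quantity that tends to $0$ with $1/w$, plus $o(1)$. The forms $d$ and $x+duh_i$ are pairwise independent. By the generalized von Neumann theorem, replacing primes by all $d$ in the class therefore costs $(\eps(w)+o(1))\prod_i\nu'(x+duh_i)$. This product is constant on the classes and has bounded mean.
\end{proof}

\begin{lem}\label{step}
One has $\|\Lambda_1\|_{\nu'}\ll_zK^{-2^{-n}}$.
\end{lem}

\begin{proof}
We may assume $|G_i|\le\mu=\prod_{\ell\in\PP_1}\nu_\ell$. Fix $u$, and keep $q$ from the last proof. For $\mathbf z=(x,d)$ put $\psi_i(\mathbf z)=x+duh_i$ and $e_p(\mathbf z)=K^{-n}p^21_{p\mid x,\,p\mid d}$. Up to $o(1)$, we must bound
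\[B_0=\E_{\mathbf z}\E_p(e_p(\mathbf z)-1)\prod_iG_i(\psi_i(\mathbf z)),\]
where $d$ is uniform in $\DD(Q)$ and $x\equiv x_0\bmod W$ is uniform in $duI$. We may add to $\mathbf z$ the vector $q\sum_is_i(-uh_i,1)$, with the $s_i$ uniform in $[1,Q^{1/2}]$. Indeed this changes its law by $O_w(Q^{-1/2})$, while $e_p\le Q^{2\delta}$ and the moments of $\mu$ stay bounded as $N\to\infty$. Now $\psi_i(\mathbf z)$ does not depend on $s_i$.

Doubling $s_1,\dots,s_j$ gives points $\mathbf z_\sigma$, $\sigma\in\{0,1\}^j$. Draw independent primes $p_\sigma$ and put
\[B_j=\E\ 1_{p_\sigma\text{ distinct}}\prod_\sigma(e_{p_\sigma}(\mathbf z_\sigma)-1)\ \prod_{i\le j}\ \prod_{\sigma:\sigma_i=0}\mu(\psi_i(\mathbf z_\sigma))\ \prod_{i>j}\prod_\sigma G_i(\psi_i(\mathbf z_\sigma)).\]
Means of such products are easy to compute. The arguments are distinct outside an event of probability $O(Q^{-1/2})$, which is negligible since $\prod p_\sigma^2\le Q^{1/50}$. Their differences are $u$ times integers of size $\LL^{O(1)}$, so they have boundedly many prime factors in $\PP_1$. By Lemma \ref{sieve}, the primes other than the $p_\sigma$ contribute $1+o(1)$. All variables are equidistributed modulo the product of the $p_\sigma$.

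Cauchy--Schwarz in $s_{j+1}$, with weight $\prod_\sigma\mu(\psi_{j+1}(\mathbf z_\sigma))$, now gives $B_j^2\ll|B_{j+1}|+E$. Here $E$ comes from the tuples in which some prime occurs in both halves, and no prime occurs more than twice. In $E$, bound $|G_i|$ by $\mu$ and $|e_p-1|$ by $e_p+1$. A prime that occurs once has local factor $2+o(1)$, since $p\mid\mathbf z_\sigma$ forces exactly $n$ arguments to be divisible by $p$. If $p$ occurs at two indices that differ only in position $j+1$, the two conditions have probability $p^{-3}$ and affect $2n-1$ arguments. The local factor is then $O(p/K+1)$. If the indices differ in another position as well, the probability is $p^{-4}$ and the factor is $O_K(1)$. Each prime has probability $O(1/p)$, so $E\ll1/K+o(1)$.

No $G_i$ remains in $B_n$, and each $p_\sigma$ has local factor $o(1)$. Thus $B_n=o(1)$, and the lemma follows.
\end{proof}

\begin{prop}\label{enlarge}
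For every $\eps>0$ there are $w$ and $M$ with the following property. For every $A\geq200$ and all sufficiently large $K$, one has for $G=F$
\[|C(1,\{1\})-C(1,\DD(\LL^A))|\le\eps+o(1).\]
\end{prop}

\begin{proof}
By Proposition \ref{transfer} and Lemma \ref{entropy}, we can choose $w$ and then $M$ so that $\|\Lambda_0\|_\nu\le\eps/2$ for all $A,K$. By \eqref{dilate}, $C(1,\{1\})$ is then within $\eps/2+o(1)$ of $\E\,C(1,\DD(\mathbf Q))$. By \eqref{dilate} again, each step from $Q_k$ to $Q_{k+1}$ changes $C(1,\DD(Q_k))$ in conditional mean by at most $\|\Lambda_1\|_\nu+o(1)$. There are $O_{M,A}(1)$ steps from $Q_0$ to $\mathbf Q$. By Proposition \ref{transfer} and Lemma \ref{step}, $\|\Lambda_1\|_\nu$ is as small as we wish if $z$, and then $K$, are large.
\end{proof}

\section{The theorem}

\begin{theo}\label{main}
Let $e_i$, $q_0$, $S$, $T$ and $t_v$ be as in Theorem C. There is a $T$-integer $t$, arbitrarily close to $t_v$ for $v\in T\setminus S$, such that each $t-e_i$ is the product of a $T$-unit, a prime $b_i\notin T$, and primes congruent to $1$ modulo $q_0$.
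\end{theo}

\begin{proof}
We may assume $|S|=s(n)$ and $t_v\ne e_i$. After multiplication by a $T$-unit, the $h_i=-e_i$ are integers and $t_v\in\Z_v$ for finite $v$. Choose a small interval $I$ around $t_\infty$ as in \S3. A prime $\ell\notin T$ can be added to $T$ by prescribing $t_\ell\in\Z_\ell$ with all $t_\ell-e_i$ units, which is possible since $\ell>n$. So we can find $W$ and $x_0$ as in \S3, with $q_0\mid W$, such that $W$ is composed of the primes of $T$ and the congruence $t\equiv x_0\bmod W'$ gives the required approximation. If $C(1,\{1\})>0$ for $G=F$, then some $t=x/u$ is as desired.

Fix $\eps>0$, and take $w,M$ from Proposition \ref{enlarge}. For large $j$ put $A=j$ and $q=j!$, and take $K\ge jq$ large enough for that proposition. Let $j$ tend to infinity so slowly with $N$ that all terms $o(1)$ above and below still tend to zero.

Fix $u\in\UU$, and classes of $x$ and $d$ modulo $q$ for which no $x+duh_i$ has a prime factor dividing $q$ but not $W$. On the class of $x+duh_i$, divide $\nu$ and $F_i$ by the constant $\prod_{\ell\mid q,\,\ell\nmid W}\nu_\ell$. Call the results $\tilde\nu_i$ and $\tilde F_i$.

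Consider at most $k_0$ arguments $m+qu\,a$, where the $a$ are linear forms, with bounded coefficients and non-constant differences, in variables of size at least $\LL^C$, with $C$ large in terms of $n$. Two arguments coincide with probability $O(\LL^{-C})$, and a prime $\ell\nmid q$ divides their difference with probability $O(1/\ell+\LL^{-C})$. By Lemma \ref{sieve} and \eqref{beta}, a product of functions $\tilde\nu_i$ at such arguments has mean $1+o(1)$. By the second moment, the same holds on all but $o(1)$ of the classes $x\bmod qu$. In other words, the $\tilde\nu_i$ satisfy the linear forms condition of \cite{GT1} on these classes.

We apply Theorem \ref{uniform} along an arbitrary ultrafilter, in the variable $|m|/g_i$ and with $q/g_i$ in place of $q$. The function is $(\tilde F_i-\theta\tilde\nu_i)/(1+\theta)$, and the majorant is $\tilde\nu_i$. Hypothesis (a) follows from the computation just made. Hypothesis (b) follows from the definition of the weights and Lemma \ref{sieve}, as $\PP\subset\PP_1$. Hypothesis (c) is the last claim of Lemma \ref{sieve}. Thus, uniformly in $u$ and in the classes modulo $q$, the function $\tilde F_i-\theta\tilde\nu_i$ has $U^n$ norm $o(1)$ on all but $o(1)$ of the classes modulo $qu$, in the range $|m|\asymp u\LL^A$.

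The generalized von Neumann theorem \cite[Proposition 7.1]{GT1}, whose proof uses only the linear forms condition, now lets us replace each $\tilde F_i$ by $\theta$ in $C(1,\DD(\LL^A))$. Summing over the classes modulo $q$, we get
\[C(1,\DD(\LL^A))\ge\theta^n\prod_{\ell>n}\Big(1-\frac n\ell\Big)\Big(1-\frac1\ell\Big)^{-n}-o(1).\]
The main term has a positive lower bound independent of $\eps$. For small $\eps$, Proposition \ref{enlarge} gives $C(1,\{1\})>0$.
\end{proof}

The passage to fibrations follows the usual argument under Schinzel's hypothesis \cite{CTSS}.

\begin{theo}\label{fibration}
Under the hypotheses of Theorem B, the set $X(\Q)$ is dense in the projection of $X(\A)^{\Br}$ to $X(\A^S)$.
\end{theo}

\begin{proof}
Let the non-split fibres lie over points among $e_1,\dots,e_n$. Let $(M_v)\in X(\A)^{\Br}$. Choose a large finite set $T\supset S$ and a model $\mathcal X$ outside $T$, with $M_v\in\mathcal X(\Z_v)$ for $v\notin T$. By the Lang--Weil estimates and Hensel's lemma we may assume the following. For $v\notin T$ and $t\in\Z_v$, the fibre $\mathcal X_t$ has a $\Z_v$-point if all $t-e_i$ are units, or if $v$ splits completely in $L$.

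Apply Harari's formal lemma \cite{Ha}, in the integral form used in \cite{CTH}, to the classes $(t-e_i,\chi)$, where $\chi$ runs through the characters of $\operatorname{Gal}(L/\Q)$. After enlarging $T$, moving the $M_v$ slightly and choosing suitable integral points at the new places, we have
\[\sum_{v\in T}\operatorname{inv}_v(t_v-e_i,\chi)=0\quad\text{for all }i,\chi,\qquad t_v=f(M_v).\]
We may assume that $f$ is smooth at these $M_v$. Take $t$ from Theorem \ref{main}, with $q_0$ the conductor of $L$, avoiding the exceptions in (ii). The invariants of $(t-e_i,\chi)$ vanish at $S$, agree with those above at $T\setminus S$, and vanish outside $T\cup\{b_i\}$. By reciprocity, $b_i$ splits completely in $L$. So $X_t$ has integral points outside $T$, points near $M_v$ for $v\in T\setminus S$, and points at $S$. We conclude by (ii).
\end{proof}

\section{The equation $\Nm_{L/\Q}(x)=P(t)$}

Here the fibres are torsors under a torus, and Theorem \ref{fibration} does not apply. We make up for the failure of strong approximation in the fibres by forcing $t$ close to the singular fibres at some auxiliary primes.

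\begin{prop}\label{torsor}
Let $L/\Q$ be cyclic, let $e_1,\dots,e_n\in\Q$ be distinct, and let $c_i\in\Q^\times$. Let $S$ consist of $s(n)$ primes that split completely in $L$. Then the variety
\[Y:\quad\Nm_{L/\Q}(x_i)=c_i(t-e_i),\qquad i=1,\dots,n,\]
satisfies strong approximation off $S$.
\end{prop}

\begin{proof}
Take $T$ as in Theorem C, so large that outside $T$ the field $L$ is unramified and the $c_i$ and $e_i-e_j$ are units. Let points $(t_v,x_{i,v})$ be given for $v\in T\setminus S$. As $Y$ is smooth, we may assume $t_v\ne e_i$. We seek a rational point close to them and integral outside $T$.

Let $R$ be the torus of elements of norm one. It is anisotropic, so $R(\A)/R(\Q)$ is compact. By Hilbert's Theorem 90 it satisfies weak approximation. Let $V=\prod_{v\in T}V_v\times\prod_{v\notin T}R(\Z_v)$ be a small neighbourhood of $1$. Then there is a finite set $\Xi\subset R(\A^T)$ with $R(\A)=R(\Q)\,\Xi V$.

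At each of the finitely many primes $\ell$ where some element of $\Xi$ is not integral, prescribe $x_{1,\ell}=\ell^k$, with $k\geq1$ so large that $\ell^k\Xi$ is integral at $\ell$. Put $t_\ell=e_1+\Nm_{L/\Q}(\ell^k)/c_1$, and take units for the other $x_{i,\ell}$. Add these primes to $T$. Repeat the construction for $i=2,\dots,n$, with $V_v=R(\Z_v)$ at the primes already added. We obtain sets $\Xi_i$ and $V_i$.

Take $t$ from Theorem \ref{main}, with $q_0$ the conductor of $L$. Then $c_i(t-e_i)$ is a local norm at every place other than $b_i$. By reciprocity $b_i$ splits completely, and by Hasse's norm theorem $c_i(t-e_i)$ is a global norm. The $i$-th equation has an adelic solution $x_i'$ that is close to the prescribed points and integral outside $T$. It therefore has a rational solution in $\Xi_iV_ix_i'$. By construction, this solution is close to the points originally given, and integral outside the original set $T$.
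\end{proof}

\begin{theo}\label{norm}
Let $L/\Q$ be cyclic and let $X$ be the variety $\Nm_{L/\Q}(x)=c\prod_{i=1}^n(t-e_i)$, with $c\in\Q^\times$ and distinct $e_i\in\Q$. If $S$ contains $s(n)$ primes that split completely in $L$, then $X(\Q)$ is dense in the projection of $X(\A)^{\Br}$ to $X(\A^S)$.
\end{theo}

\begin{proof}
We may assume that $S$ consists of these primes. If $\prod c_i=c$, the map $(t,x_1,\dots,x_n)\mapsto(t,\prod x_i)$ makes $Y$ a torsor over $X$ under the kernel of the product map $R^n\to R$. Indeed, over the open set where $t\ne e_j$ for all $j\ne i$, the $x_j$ with $j\neq i$ are invertible and determine $x_i$. These open sets cover $X$.

Since $H^1(\Q,R)=\Q^\times/\Nm_{L/\Q}L^\times$, the twists of this torsor are the varieties $Y$ for the other choices of $c_i$ with product $c$. By descent theory for tori \cite{HS}, every point of $X(\A)^{\Br}$ lifts to an adelic point of one of them. Proposition \ref{torsor} completes the proof.
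\end{proof}

Taking $L=\Q(\sqrt{-a})$, with $-a$ not a square, gives the result for \eqref{chatelet}. If $a$ and the coefficients of $P$ are $S$-integers, that equation has a solution in $S$-integers if and only if it has an adelic solution, integral outside $S$, that is orthogonal to the Brauer group.

\end{document}
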